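\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}

\title[Exotic monodromies of Gorenstein singularities]{Exotic monodromies of Gorenstein surface singularities and family Seiberg--Witten theory}
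\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the monodromy of a smoothing of a Gorenstein surface singularity is not smoothly isotopic to the identity relative to the boundary if the total space has odd geometric genus. This contains Miyazawa's theorem on the boundary Dehn twist of $M_c(2,q,r)$ and requires no circle action. We also show that the monodromy has infinite order for every complete intersection singularity of geometric genus one, and we prove Mu\~noz-Ech\'aniz's conjectural formula for the spin number.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism of a compact $4$-manifold $M$ that fixes $\partial M$ is \emph{exotic relative to the boundary} if it is non-trivial in $\pi_0\Diff(M,\partial M)$ and trivial in $\pi_0\Homeo(M,\partial M)$. It is \emph{exotic} if the same holds for $\pi_0\Diff(M)$ and $\pi_0\Homeo(M)$. Exotic diffeomorphisms were discovered by Ruberman \cite{Ru}.

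Dehn twists along $3$-manifolds give explicit examples. Kronheimer--Mrowka \cite{KM} treated the neck of $K3\#K3$, and Konno--Mallick--Taniguchi \cite{KMT} treated the boundaries of the Milnor fibers $M_c(2,3,7)$ and $M_c(2,3,11)$. Miyazawa \cite{Mi} showed that the boundary Dehn twist on $M_c(2,q,r)$ is exotic relative to the boundary when $q,r$ are odd and coprime and $(q-1)(r-1)/4$ is odd. His proof uses a square root of the twist.

These twists are powers of the monodromy $\psi$ of the Milnor fibration. Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz \cite{KLMM1} showed that $\psi$ has infinite order for weighted homogeneous hypersurface singularities of geometric genus $p_g=1$. In \cite{KLMM2} they deduce the same for all non-ADE weighted homogeneous ones, and for their $\mu$-constant deformations, from an extension principle of Kang--Park--Taniguchi \cite{KPT}, which we do not use. They conjecture that $\psi$ has infinite order for every non-ADE isolated hypersurface singularity. In \cite{KLMM3} they introduce an obstruction to isotopy, the spin number of a configuration of vanishing cycles. Mu\~noz-Ech\'aniz \cite{ME} computed it for weighted homogeneous polynomials and conjectured a formula in general.

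In this paper we work without weighted homogeneity. We begin with the applications. Spectral numbers are normalized to lie in $(-1,2)$, and $\mathrm{Sp}^-(f)$ is the multiset of the negative ones.

\begin{theorem}\label{hyper}
Let $f\colon(\C^3,0)\to(\C,0)$ have an isolated critical point whose link is a rational homology sphere. Suppose that $\psi^d$, $d\ge1$, acts trivially on the homology of the Milnor fiber. If the integer
\[
N(f,d)=d\sum_{\alpha\in \mathrm{Sp}^-(f)}\lvert\alpha\rvert
\]
is odd, then $\psi^d$ is exotic relative to the boundary. If in addition the link is not Seifert fibered, then $\psi^d$ is exotic.
\end{theorem}

For $f=x^2+y^q+z^r$ and $d=2qr$ this is Miyazawa's theorem (Example \ref{ex1}). For even $d$ one could also apply his criterion \cite[Theorem 1.3]{Mi} to $\psi^{d/2}$, but for odd $d$ this square root is not available (Example \ref{ex2}).

\begin{theorem}\label{infinite}
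The monodromy of every smoothing of an isolated complete intersection surface singularity with $p_g=1$ has infinite order in $\pi_0\Diff(M,\partial M)$. In particular the conjecture of \cite{KLMM2} holds when $p_g=1$.
\end{theorem}

\begin{theorem}\label{spin}
Let $f\colon(\C^3,0)\to(\C,0)$ have an isolated critical point, with monodromy of finite order $d$ on $H_2(M;\R)$. Then its spin number is
\[
\Delta(f)=d\sum_{\alpha\in\mathrm{Sp}^-(f)}\alpha ,
\]
as an element of $\Z$ if $b^+(M)=2$ and of $\Z/2$ if $b^+(M)>2$.
\end{theorem}

Theorem \ref{spin} is \cite[Conjecture 1.6]{ME}. Theorem \ref{hyper} is a special case of our main theorem, which needs neither a square root nor vanishing spheres.

\begin{theorem}\label{main}
Let $t\colon(\cX,o)\to(\C,0)$ be a smoothing of a normal Gorenstein surface singularity, with Milnor fiber $M$ and monodromy $\psi$. If the geometric genus $p_g(\cX)$ of the threefold singularity $\cX$ is odd, then $\psi$ is non-trivial in $\pi_0\Diff(M,\partial M)$.
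\end{theorem}

Suppose that $M$ is simply connected, $\partial M$ is a rational homology sphere, and $\psi$ acts trivially on $H_2(M)$. Then $\psi$ is trivial in $\pi_0\Homeo(M,\partial M)$ by Orson--Powell \cite{OP}, so Theorem \ref{main} shows that it is exotic relative to the boundary.

We do not prove the conjecture of \cite{KLMM2} in full. When the surface singularity has $p_g\ge2$ our obstruction lies in $\Z/2$, and in the setting of Theorem \ref{hyper} it says nothing about $\psi^{2d}$.

As in \cite{KM,Mi,KLMM3}, the proof of Theorem \ref{main} compares a framing of the Dirac index with a framing of $H^+$. For a closed base this comparison is due to Baraglia--Konno \cite{BK}. We prove a version for families over a disk that are K\"ahler over the boundary circle. We then evaluate one term by Serre duality and the other by counting square integrable forms. Theorems \ref{infinite} and \ref{spin} rest on a local statement: the $2$-forms that are not square integrable on the singular fiber frame $H^+$ on all nearby fibers.

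\section{Review of smoothings}

A \emph{smoothing} of a normal surface singularity $(X,o)$ is a flat germ $t\colon(\cX,o)\to(\C,0)$ with $t^{-1}(0)=X$ and smooth nearby fibers. We use the following notation and facts.
\begin{itemize}
\item $\cX$ is Cohen--Macaulay and smooth outside $o$. It is Gorenstein if $X$ is.
\item $\D\subset\C$ is a small closed disk, and the \emph{Milnor tube} is the part of $t^{-1}(\D)$ in a Milnor ball. The boundary of the tube is the union of an $M$-bundle over $\partial\D$ and $Y\times\D$, where $Y=\partial M$ is the link of $X$. This defines $\psi\in\pi_0\Diff(M,\partial M)$. A base change of degree $d$ replaces $\psi$ by $\psi^d$.
\item The geometric genus of $X$, or of $\cX$, is the dimension of the space of germs of holomorphic forms of top degree on the complement of $o$, modulo the square integrable ones.
\item Let $K$ be the canonical cycle and $s$ the second Betti number of a resolution of $X$. If $X$ is Gorenstein, then by \cite{Du,St83}
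\begin{equation}\label{durfee}
b_1(Y)+b^+(M)=2p_g(X),\qquad \sigma(M)=-8p_g(X)-K^2-s.
\end{equation}
\end{itemize}

\subsection{A projective model}
We need Looijenga's globalization \cite{Lo86} with some additional properties.

\begin{lemma}\label{global}
Let $X$ be Gorenstein. There is a flat projective family of surfaces $\pi\colon\cZ\to\mathbb P^1$, with fibers $Z_t$ and a point $o\in Z_0$, that has the following properties.
\begin{enumerate}
\item[(a)] The germ of $\pi$ at $o$ is isomorphic to the given smoothing. The space $\cZ\setminus o$ is smooth, and the critical points of $\pi$ on it are non-degenerate and lie outside $Z_0$.
\item[(b)] The numbers $h^q(Z_t,\cO)$ do not depend on $t$. Some subspace of $H^1(\cZ,\cO)$ restricts isomorphically to $H^1(Z_t,\cO)$ for every $t$.
\item[(c)] For a smooth fiber $Z$ we have $b^+(Z)\ge3$, the number $\chi(\cO_Z)$ is even, and $\langle K_Z\,ab,[Z]\rangle\in4\Z$ for all $a,b\in H^1(Z;\Z)$.
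\item[(d)] The sections of $\omega_\cZ$ over $\pi^{-1}(\C)$ realize all jets at $o$ up to any order prescribed in advance.
\end{enumerate}
\end{lemma}

\begin{proof}
By Artin's algebraization theorem \cite{Ar} and resolution of singularities, $(\cX,o)$ is the germ of a projective threefold $P$ that is smooth outside $o$. The function $t$ has no critical point on $\cX\setminus o$, so it is finitely determined \cite{BR}. That is, for some $k$, each germ congruent to $t$ modulo $\mathfrak m_o^k$ is obtained from $t$ by an automorphism of $(\cX,o)$.

Let $A$ be very ample and let $L=A^{4m}$ with $m\gg0$. Choose a general section $s_1$ of $L$. Then choose a general section $s_0$ subject to $s_0\equiv ts_1$ modulo $\mathfrak m_o^k$. Let $\cZ\subset P\times\mathbb P^1$ be the total space of the pencil $s_0/s_1$. The sections of $\mathfrak m_o^k\otimes L$ generate $1$-jets at all points other than $o$, so Bertini's and Sard's theorems give (a). Over $\C$ we have $\omega_\cZ\cong\omega_P\otimes L$, which gives (d).

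Since $P$ is Cohen--Macaulay, $H^q(P,L^{-1})=0$ for $q\le2$. Hence $H^q(P,\cO)\cong H^q(Z_t,\cO)$ for $q\le1$. As $\chi(\cO_{Z_t})$ is constant, (b) follows.

For large $m$ we have $h^2(\cO_Z)>0$, so $b^+(Z)\ge3$. The function $n\mapsto\chi(\cO_P)-\chi(A^{-n})$ is an integral combination of $\binom n1,\binom n2,\binom n3$. These are even for $n=4m$, so $\chi(\cO_Z)$ is even. Finally, by the Lefschetz theorem for $P\setminus o$ \cite{GM}, the classes $a$ and $b$ are restrictions of integral classes on $P\setminus o$. So is $K_Z$. In $H_4(P\setminus o;\Z)$ the class $[Z]$ is $4m$ times that of a general member of $\lvert A\rvert$. This proves (c).
\end{proof}

\section{Definitions of the framing numbers and calculations}

\subsection{Families that are K\"ahler over the boundary}\label{kahler}
Let $E\to\D$ be a smooth family of closed oriented $4$-manifolds with a fiberwise spin$^c$ structure. Assume that over $\partial\D$ it is a family of K\"ahler surfaces with their canonical spin$^c$ structures, and extend the metrics over $\D$. Let $D$ be the family of Dirac operators. Over $\partial\D$ we have
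\[
\ind D=H^{0,0}+H^{0,2}-H^{0,1},\qquad H^1(E)\cong H^{0,1},\qquad H^+(E)\cong\R\kappa\oplus H^{0,2},
\]
where $\kappa$ is the K\"ahler form and the last two are isomorphisms of real bundles.

Choose complex frames $\theta_q$ of $H^{0,q}$ over $\partial\D$, with $\theta_0=1$. They trivialize all three bundles over $\partial\D$. Let $n\in\Z$ be the relative first Chern number of $\ind D$. Let $w^1,w^+\in\Z/2$ be the relative second Stiefel--Whitney numbers of $H^1(E)$ and $H^+(E)$.

\begin{proposition}\label{constraint}
If the fiber $Z$ satisfies Lemma \ref{global}(c), then
\[
n+w^1+w^+\equiv0\pmod 2.
\]
\end{proposition}

\begin{proof}
Over $\partial\D$ we use the standard perturbation of the Seiberg--Witten equations of a K\"ahler surface, for which the canonical connection and the constant spinor $(r,0)\in\Omega^{0,0}\oplus\Omega^{0,2}$, $r>0$, form a solution. It is the only solution up to gauge \cite{Ta,Mo}. Identify $i\Omega^1$ with $\Omega^{0,1}$, and $i\Omega^0\oplus i\Omega^+$ with $\Omega^{0,0}\oplus\Omega^{0,2}$. Up to positive normalizing constants, the linearized equations together with the gauge fixing condition are
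\[
L_r(\phi,a)=(D\phi+ra,\;D^*a-r\phi),\qquad D=\bar\partial+\bar\partial^* .
\]
This operator preserves the harmonic forms and their orthogonal complement. On the complement it is invertible for all $r\ge0$. On the harmonic forms it is $\pm r$ times the identity of each $H^{0,q}$. Thus $L_r$ is invertible for $r>0$, and the trivialization of $\ind L_0$ that it defines is the tautological identification
\begin{equation}\label{taut}
\ker L_0=H^{0,*}=\operatorname{coker}L_0 .
\end{equation}

Let $\cB\to\D$ be the bundle of irreducible configurations modulo gauge, and let $\Gamma\subset\cB$ be the circle formed by the above solutions. The linearized operators form a family $L$ of real Fredholm operators of index $0$ on $\cB$, invertible on $\Gamma$. Put
\[
w=w_2(\ind L)\in H^2(\cB,\Gamma;\Z/2).
\]
We evaluate $w$ on two surfaces with boundary $\Gamma$.

Extend the perturbation generically over $\D$. There are no reducible solutions because $b^+(Z)\ge3$. The parametrized moduli space $p\colon\cM\to\D$ is therefore a compact orientable surface with boundary $\Gamma$. We have $\ind L=T\cM-p^*T\D$ on $\cM$, and the trivialization on $\Gamma$ is given by $dp$. Hence
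\[
\langle w,[\cM]\rangle\equiv\chi(\cM)-\chi(\D)\equiv0,
\]
since $\cM$ is orientable and has one boundary circle.

Next extend the connections and the non-zero spinors from $\partial\D$ to $\D$. This gives a disk $\D_0\subset\cB$ with boundary $\Gamma$. Scaling the spinor to zero identifies $\ind L$ on $\D_0$ with $\ind D+H^1(E)-H^+(E)-\R$. The identification \eqref{taut} matches the frames $\theta_q$ on its two sides, so $\langle w,[\D_0]\rangle=n+w^1+w^+$.

The class $[\cM]-[\D_0]$ comes from $H_2(\cB;\Z/2)$, and $\cB\simeq\mathbb{CP}^\infty\times T^{b_1(Z)}$. On $\cB$ the class $w_2(\ind L)$ is the reduction of the first Chern class of the universal Dirac index. By the families index theorem (see \cite{LL}), this Chern class is
\[
\pm\chi(\cO_Z)\,u\;\pm\;\frac12\sum_{i<j}\langle K_Z\,a_ia_j,[Z]\rangle\,y_iy_j .
\]
Here $u$ generates $H^2(\mathbb{CP}^\infty)$, the $a_i$ form a basis of $H^1(Z;\Z)$, and the $y_i$ form the dual basis of $H^1(T^{b_1(Z)};\Z)$. This class is even by (c), so the two evaluations agree.
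\end{proof}

\subsection{The framing of the Dirac index}\label{dirac}
In this subsection and the next, assume that $X$ is Gorenstein and that $\psi$ is trivial in $\pi_0\Diff(M,\partial M)$. Take $\cZ$ as in Lemma \ref{global}.

The boundary of the Milnor tube is fiberwise diffeomorphic to $\partial(M\times\D)$. Replace the tube in $\pi^{-1}(\D)$ by $M\times\D$. The result is a smooth family $E\to\D$ that agrees with $\cZ$ over $\partial\D$. There we use the K\"ahler metrics induced by a projective embedding of $\cZ$.

A generator $\Omega$ of $\omega_{\cX,o}$ gives a trivialization $\Omega/dt$ of the fiberwise canonical bundle along $\partial(M\times\D)$. Hence the canonical spin$^c$ structure there comes from a spin structure. The group $\pi_1(\partial(M\times\D))$ is generated by $\pi_1(M)$, so this spin structure is determined by its restriction to one fiber. It therefore extends over $M\times\D$. This gives a fiberwise spin$^c$ structure on $E$.

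By (b), the sheaves $R^q\pi_*\cO$ are vector bundles. We take $\theta_q$ to be the boundary values of frames of these bundles over $\D$, with $\theta_1$ coming from $H^1(\cZ,\cO)$.

\begin{lemma}\label{nzero}
With these choices $n=0$.
\end{lemma}

\begin{proof}
Let $B\to\mathbb P^1$ be a connected double cover that is branched at all non-zero critical values of $\pi$ and unbranched over $\D$. Pull back $\cZ$, and take small resolutions of the nodes that arise from the critical points. By \cite{At}, the resulting family $\hat\cZ\to B$ is smooth except at two copies of $o$. The numbers $h^q(\cO)$ of its fibers are constant. Replacing both Milnor tubes by $M\times\D$ gives a smooth family $\hat E\to B$.

Let $\cZ^\circ$ be the complement of the two tubes. The form $\Omega$ lifts $c_1(\cZ^\circ)$ to a class $c\in H^2(\cZ^\circ,\partial\cZ^\circ)$. Put
\[
I=\tfrac1{48}\langle c^3-p_1c,[\cZ^\circ,\partial\cZ^\circ]\rangle .
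\]
The spin$^c$ structure of the closed $6$-manifold $\hat E$ is spin on the inserted pieces, so the index of its Dirac operator is $I$.

We claim that $\chi(\hat\cZ,\cO)=I$ as well. By the projection formula, $\chi(\hat\cZ,\omega)-\chi(\hat\cZ,\cO)$ is unchanged when both line bundles are pulled back to a resolution. The pullback of $\omega$ is trivialized by $\Omega$ over the tubes, and the Todd class of $\cZ^\circ$ is $e^{c/2}\hat A$. The Riemann--Roch theorem on the resolution therefore gives
\[
\chi(\hat\cZ,\omega)-\chi(\hat\cZ,\cO)=\int_{\cZ^\circ}(e^{-c}-1)e^{c/2}\hat A=-2I .
\]
Before the small resolutions our threefold is projective and Gorenstein, so $\chi(\omega)=-\chi(\cO)$ by Serre duality. The small resolutions change neither number. This proves the claim.

Let $\lambda$ be the determinant of the derived direct image of $\cO_{\hat\cZ}$ on $B$. The families index theorem and the Leray spectral sequence give, respectively,
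\[
I=\deg(\ind D)+\chi(\cO_Z)\chi(\cO_B),\qquad
\chi(\hat\cZ,\cO)=\deg\lambda+\chi(\cO_Z)\chi(\cO_B).
\]
Outside the two disks, Hodge theory identifies $\det\ind D$ with $\lambda$. The frames $\theta_q$ trivialize $\lambda$ over both disks. Thus $\deg(\ind D)=\deg\lambda+2n$, and $n=0$.
\end{proof}

\subsection{The framing of $H^+$}
We keep the assumptions of Subsection \ref{dirac}. The local system $H^2(Z_t;\R)$ on $\D\setminus0$ is then trivial.

\begin{lemma}\label{hodge}
\begin{enumerate}
\item We have $w^1=0$ and $w^+\equiv p_g(\cX)\pmod2$.
\item Suppose that $p_g(X)>0$. Then there is a section $\omega$ of $\pi_*\omega_{\cZ/\D}$ that is not square integrable on $X$ and satisfies
\[
[\omega|_{Z_t}]=t^{-a}(v+O(t)),\qquad a\ge1 .
\]
The real and imaginary parts of $v$ span a positive plane in the image of $H^2(M,\partial M;\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On a projective resolution of $\cZ$, each class in $H^1(\cO)$ is the $(0,1)$-part of a real class. So the real frame given by $\theta_1$ is flat, and $w^1=0$.

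Let $\cH=\pi_*\omega_{\cZ/\D}$, which is dual to $R^2\pi_*\cO$. The frame $\theta_2$ is dual to a frame of $\cH$ over $\D$. It differs from the complex conjugate of that frame by positive Hermitian matrices. Hence we may compute $w^+$ from the real and imaginary parts of a frame of $\cH$.

Since the monodromy is trivial, the period map extends to a holomorphic map from $\D$ to the period domain, by Griffiths' theorem \cite[(4.11)]{Sch}. So the spaces $H^{2,0}(Z_t)$ extend to a subbundle $\overline\cH$ of $H^2(Z;\C)\times\D$ on which the Hodge norm is positive definite. The real parts of its elements, together with $[\kappa]$, span maximal positive subspaces. As the space of such subspaces is contractible, $H^+(E)\cong\R\kappa\oplus\overline\cH$ relative to $\partial\D$.

A holomorphic section $\omega$ over $\D\setminus0$ extends to $\overline\cH$ exactly when its Hodge norm is square integrable in $t$. By Fubini's theorem, this says that $\omega\wedge dt$ is square integrable. Such a form extends holomorphically over $Z_0\setminus o$. Therefore $\overline\cH$ is the subsheaf of $\cH$ consisting of those $\omega$ for which $\omega\wedge dt$ is square integrable near $o$. By (d), its colength is $p_g(\cX)$. The determinant of $\overline\cH\to\cH$ thus has winding number $p_g(\cX)$ on $\partial\D$, which proves (1).

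(2) By (d), some section $\omega$ of $\cH$ is not square integrable on $X$. By Fatou's lemma its Hodge norm tends to infinity as $t\to0$. Hence it has a pole as a section of $\overline\cH$. The leading coefficient $v$ is a non-zero element of $\overline\cH_0$, so its real and imaginary parts span a positive plane. The class of $\omega$ on $Z_t\setminus M$ stays bounded, so $v$ restricts to zero there.
\end{proof}

\subsection{The spin number}\label{secspin}
We now drop the assumption on $\psi$. Let $X$ be a complete intersection, and assume only that $\psi$ acts trivially on $H^2(M;\R)$. Put
\[
V=\ker\bigl(H^2(M;\R)\to H^2(Y;\R)\bigr).
\]
The intersection form is non-degenerate on $V$. For a closed form $\xi$ with $\xi|_Y=d\eta$ it is given by
\begin{equation}\label{square}
[\xi]^2=\int_M\xi\wedge\xi-\int_Y\eta\wedge d\eta .
\end{equation}
A \emph{positive frame} is a linear isomorphism from $\R^{b^+(M)}$ onto a positive subspace of $V$. The space of positive frames is homotopy equivalent to $O(b^+(M))$.

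The versal base of $X$ is smooth, and the general point of the discriminant corresponds to a node \cite{Lo84}. Translating the classifying arc by $\epsilon$ times a general vector, we extend the smoothing to a family $M_{t,\epsilon}$. For general small $\epsilon$ it is a Lefschetz fibration over $\D$. Near a critical value we pass to the double cover and take a small resolution. In this way the spaces $V$ form a flat orbifold bundle on $\D$, with trivial monodromy along $\partial\D$.

Choose a continuous positive frame of this orbifold bundle over $\D$. Along $\partial\D$ it is a loop of positive frames of $V$. The class of this loop in $\pi_1SO(b^+(M))$ is the \emph{spin number} of the vanishing cycles \cite{KLMM3}, \cite[Definitions 1.1 and 2.1]{ME}. When $b^+(M)=2$ its sign depends on a convention. We use frames of the form $\zeta\mapsto\re(\zeta\omega)$, $\zeta\in\C$, with $\omega$ holomorphic, and count the rotation of $\zeta$ as $+1$. This gives the sign of \cite[Theorem 1.4]{ME} for weighted homogeneous polynomials.

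\begin{proposition}\label{local}
Let $\omega_1,\dots,\omega_g$ be germs of sections of $\omega_{\cX/\D}$ with
\[
[\omega_j|_{M_t}]=t^{-a_j}(v_j+O(t))\in H^2(M;\C),\qquad a_j\in\Z_{\ge0}.
\]
Assume the following.
\begin{enumerate}
\item No non-trivial linear combination of the $\omega_j$ is square integrable on $X$.
\item The real and imaginary parts of the $v_j$ with $a_j>0$ form a positive frame of $V$.
\item The real and imaginary parts of the $v_j$ with $a_j=0$ restrict to a basis of $H^2(Y;\R)$.
\end{enumerate}
Then the spin number is $-\sum_ja_j$.
\end{proposition}

\begin{proof}
Extend the $\omega_j$ to sections of the relative dualizing sheaf of the family $M_b$, $b=(t,\epsilon)$. Let $W=W_+\oplus W_0$ be their complex span, split according to whether $a_j>0$ or $a_j=0$. The elements of $W$ lift to holomorphic relative forms on the small resolutions. Their classes are therefore continuous in the orbifold charts. For a nodal fiber, $M_b$ will denote its resolution.

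We claim that there is a neighborhood of $b=0$ with the following property. If the fiber over $b$ has at most nodes, $0\ne\omega\in W$, and $\re\omega$ is exact on $\partial M_b$, then $[\re\omega]^2>0$.

To see this, let $\omega$ lie on the unit sphere of $W$. The boundaries $\partial M_b$ form a smooth family near $b=0$. So the primitive $\eta$ in \eqref{square} can be chosen with a bound independent of $b$ and $\omega$, and
\[
[\re\omega]^2\ge\frac12\int_{M_b}\omega\wedge\bar\omega-C
\]
for a constant $C$. If $b_i\to0$ and $\omega^{(i)}\to\omega$, then the integrals tend to infinity, by Fatou's lemma and (1). Since the sphere is compact, the claim follows.

The real linear map $W\to H^2(Y;\R)$, $\omega\mapsto[\re\omega|_{\partial M_b}]$, is continuous in $b$. By (3) it is an isomorphism on $W_0$ at $b=0$. Near $b=0$ its kernel is thus the graph of a continuous family of real linear maps $\ell_b\colon W_+\to W_0$. By (2) we have $\dim_\R W_+=b^+(M)$. So the claim shows that
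\[
\Theta_b\colon W_+\to V,\qquad \Theta_b(\omega)=[\re(\omega+\ell_b\omega)],
\]
is a positive frame. For small $\D$ and $\epsilon$ it is defined over all of $\D\times\{\epsilon\}$. Letting $\epsilon\to0$ along $\partial\D$, we see that the spin number is the class of the loop $\Theta_{t,0}$, $t\in\partial\D$.

Define $\Lambda_t\colon W_+\to W_+$ by $\Lambda_t\omega_j=t^{a_j}\omega_j$. As $t\to0$, the positive frames $\Theta_{t,0}\Lambda_t$ converge to
\[
\sum\zeta_j\omega_j\longmapsto\re\sum\zeta_jv_j ,
\]
which is a positive frame by (2). Hence the loop $\Theta_{t,0}\Lambda_t$ is null-homotopic. The spin number is therefore the class of $\Lambda_t^{-1}$, namely $-\sum a_j$.
\end{proof}

\section{Exotic diffeomorphisms}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\psi$ is trivial. By Lemma \ref{global}(c), Proposition \ref{constraint} applies to the family $E$ of Subsection \ref{dirac}. Lemmas \ref{nzero} and \ref{hodge} then give
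\[
0\equiv n+w^1+w^+\equiv p_g(\cX)\pmod2 .\qedhere
\]
\end{proof}

\subsection{Geometric genus one}

\begin{lemma}\label{euler}
Let $X$ be a complete intersection with $p_g(X)=1$ whose link $Y$ is a rational homology sphere. Let $E\to B$ be a bundle over a closed oriented surface with structure group $\Diff(M,\partial M)$. If the plane bundle $H^+(E)$ is orientable, then its Euler number is zero.
\end{lemma}

\begin{proof}
The Milnor fiber is simply connected and spin, and its spin structure induces the canonical spin$^c$ structure on $Y$. Let $\delta$ be the Fr{\o}yshov invariant of this structure, defined from the Seiberg--Witten Floer spectrum with rational coefficients. Then $2\delta$ is the Heegaard Floer correction term (see \cite{LM} and the introduction of \cite{LRS}). We first show that
\begin{equation}\label{delta}
-\sigma(M)/8=\delta+1 .
\end{equation}

For an integral cycle $l$ on a good resolution, put $\chi(l)=-l\cdot(l+K)/2$. If $l>0$, then $\chi(l)=\chi(\cO_l)\ge1-p_g(X)=0$. Also $\chi(-l)=\chi(\cO_l(K))\ge0$, by Grauert--Riemenschneider vanishing. For effective cycles $l_1,l_2$ without common components it follows that
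\[
\chi(l_1-l_2)=\chi(l_1)+\chi(-l_2)+l_1\cdot l_2\ge0 .
\]
In particular the resolution graph is elliptic. For such graphs N\'emethi \cite[Section 8]{Ne} shows that the correction term is $\max_l((K+2l)^2+s)/4$. Since $(K+2l)^2=K^2-8\chi(l)$, we get $8\delta=K^2+s$. Now \eqref{durfee} gives \eqref{delta}.

The rest is the Euler class argument of \cite{Ba,KT}, with rational coefficients. A diffeomorphism that fixes $\partial M$ has a unique lift to the spin structure that is the identity over $\partial M$. So $E$ is a spin family. Its relative family Bauer--Furuta invariant \cite{KT} is a fiberwise $S^1$-map
\[
S^{A\oplus U}\longrightarrow S^{A'\oplus U'}\wedge J .
\]
Here $A,A'$ are complex bundles over $B$, $U,U'$ are real bundles, and $J$ is a Conley index of $Y$ with $J^{S^1}\simeq S^k$. On the fixed sets the map is induced by a linear injection $U\to U'\oplus\R^k$ with cokernel $H^+(E)$. We may take $U$ trivial, so that $U'$ is orientable.

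Write $H^*_{S^1}(pt;\Q)=\Q[u]$. Let $j$ be the least integer for which some class $x\in\tilde H^{k+2j}_{S^1}(J;\Q)$ restricts to $u^j$ times the generator on $S^k$. The definition of $\delta$ and the index formula give
\[
\rk A-\rk A'-j=-\sigma(M)/8-\delta=1 .
\]
Pull back the product of $x$ and the Thom class of $A'\oplus U'$, and restrict to the fixed sets. For some $\beta\in H^*(B;\Q)[u]$ we obtain
\[
\beta\,e_{S^1}(A)=e(H^+(E))\,e_{S^1}(A')\,u^j .
\]
As a polynomial in $u$, the class $e_{S^1}(A)$ is monic of degree $\rk A$, whereas the right side has smaller degree. So both sides vanish, and $e(H^+(E))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
Suppose that $\psi$ has finite order. After a base change we may assume that it is trivial.Lemma \ref{hodge}(2) shows that $b^+(M)\ge2$. By \eqref{durfee} we then have $b^+(M)=2$ and $b_1(Y)=0$. The form $\omega$ of that lemma satisfies the assumptions of Proposition \ref{local} with $g=1$. So the perturbed Lefschetz fibration has spin number $-a\ne0$.

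Take a double cover of $\D$ with two boundary circles that is branched at all critical values, and at one regular value if necessary. Pull back the fibration and take small resolutions. We obtain a smooth $M$-bundle with trivialized boundary, whose monodromy around each boundary circle is $\psi$. Since $\psi$ is trivial, the bundle extends over the closed surface $B$ obtained by attaching two disks.

Outside these disks, $H^+$ is trivialized by the frame $\Theta$. On the boundary of each disk this frame has winding number $-a$ with respect to the flat trivialization. Thus $H^+$ is orientable and has Euler number $\pm2a\ne0$. This contradicts Lemma \ref{euler}.
\end{proof}

\subsection{Hypersurfaces}
Let $f$ have an isolated critical point, and let $\cX_d=\{f=t^d\}\subset\C^3\times\C$. The function $t$ makes $\cX_d$ a smoothing with monodromy $\psi^d$.

\begin{proof}[Proof of Theorem \ref{hyper}]
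By M.~Saito \cite{Sa}, $p_g(\cX_d)$ is the number of non-positive spectral numbers of $f-t^d$. By the Thom--Sebastiani formula, the spectral numbers of $f-t^d$ are $\alpha+i/d$, where $\alpha$ runs over those of $f$ and $1\le i\le d-1$. Each $d\alpha$ is an integer greater than $-d$. Hence $p_g(\cX_d)=N(f,d)$, and Theorem \ref{main} together with \cite{OP} gives the first assertion.

If $Y$ is not Seifert fibered, then it is a Haken manifold whose fundamental group has trivial center. In that case $\pi_1\Diff(Y)=0$ by \cite{Ha76,Ha83}. Hence $\pi_0\Diff(M,\partial M)\to\pi_0\Diff(M)$ is injective, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
By definition, $\Delta(f)$ is the spin number of a distinguished basis of vanishing cycles repeated $d$ times. These are the vanishing cycles of the perturbation $f+\epsilon h=t^d$ of $\cX_d$, where $h$ is a general affine function. So it suffices to find forms on $\cX_d$ as in Proposition \ref{local}.

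Split $H^2(M;\C)=H_{\ne1}\oplus H_1$ according to the eigenvalues of the monodromy. Since the monodromy has finite order, $H_{\neq1}=V\otimes\C$, and $H_1$ restricts isomorphically to $H^2(Y;\C)$. We use the following results of Steenbrink and Varchenko; see \cite{St77} and \cite[Chapters 13 and 14]{AGV}.
\begin{itemize}
\item For monodromy of finite order, $H_{\ne1}$ is a pure Hodge structure of weight $2$, polarized by the intersection form. The space $H_1$ is pure of type $(2,1)+(1,2)$.
\item Let $\alpha_1,\dots,\alpha_g$ be the non-positive spectral numbers. There are forms $\omega_j=\phi_j\,dx\,dy\,dz/df$ whose classes on $f=\tau$ have leading terms $\tau^{\alpha_j}v_j$, where the $v_j$ form a basis of the Hodge subspace $F^2$. We have $v_j\in H_1$ if $\alpha_j=0$, and $v_j\in H_{\ne1}$ otherwise.
\item Suppose that $\phi\,dx\,dy\,dz/f$ has no pole along the exceptional divisors of an embedded resolution. Then the class of $\phi\,dx\,dy\,dz/df$ tends to zero with $\tau$.
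\end{itemize}
Put $\tau=t^d$ and $a_j=-d\alpha_j$. The first two facts give the required expansions and assumptions (2) and (3).

If $\phi\,dx\,dy\,dz/df$ is square integrable on $X$, then it extends holomorphically to the strict transform. By Grauert--Riemenschneider vanishing, it is the residue of a $3$-form with a simple pole along the strict transform and no other pole. This $3$-form differs from $\phi\,dx\,dy\,dz/f$ by a holomorphic one, so the third fact applies. The class of a non-trivial combination of the $\omega_j$ does not tend to zero. This proves assumption (1).

Proposition \ref{local} now gives $\Delta(f)=-\sum a_j=d\sum_{\alpha\in\mathrm{Sp}^-(f)}\alpha$.
\end{proof}

\subsection{Examples}
The polynomials below are convenient and Newton non-degenerate. Their non-positive spectral numbers are $\nu(m)-1$, where $\nu$ is the Newton degree and $m\in\Z_{>0}^3$ satisfies $\nu(m)\le1$. The characteristic polynomials are given by Varchenko's formula. See \cite{AGV} for both facts.

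\begin{example}\label{ex1}
Let $f=x^2+y^q+z^r$ with $q,r$ odd and coprime, and let $d=2qr$. Then $\psi^d$ is the boundary Dehn twist \cite[Proposition 2.14]{KLMM1}. Each term $d\lvert\alpha\rvert=qr-2jr-2kq$ of $N(f,d)$ is odd, so $N(f,d)\equiv p_g(X)\pmod 2$.

By \eqref{durfee} we have $4p_g(X)=(q-1)(r-1)+\sigma(M)$. The signature is divisible by $8$, since the intersection form is even and unimodular. Thus
\[
N(f,d)\equiv(q-1)(r-1)/4\pmod 2,
\]
and Theorem \ref{hyper} recovers \cite[Theorem 1.1]{Mi}.
\end{example}

\begin{example}\label{ex2}
Let $f=x^5+x^3y^5+y^{15}+z^3$. The curve $x^5+x^3y^5+y^{15}$ has the square-free characteristic polynomial $\Phi_1\Phi_9\Phi_{25}\Phi_{45}$. So the monodromy of $f$ has the odd order $d=225$ on homology and has no eigenvalue $1$. In particular the link is a rational homology sphere. The Newton degree is
\[
\nu(i,j,k)=\min\Bigl\{\frac{5i+2j}{25},\frac{10i+3j}{45}\Bigr\}+\frac k3 .
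\]
The numbers $d\lvert\alpha\rvert$ are $87,70,55,42,40,25,24,12,10,6$, with sum $371$. Hence $\psi^{225}$ is exotic relative to the boundary.
\end{example}

\begin{example}
Let $f=x^3+x^2y^3+y^{2k}+z^2$ with $k\ge5$. The only point of $\Z^3_{>0}$ with $\nu\le1$ is $(1,1,1)$, so $p_g=1$. The curve $x^3+x^2y^3+y^{2k}$ has characteristic polynomial
\[
(\lambda-1)(\lambda^6+\lambda^3+1)(\lambda^{2k}+1),
\]
which is square-free and non-zero at $-1$. So the link is a rational homology sphere and the monodromy has finite order on homology. By \cite{OP}, $\psi$ has finite order in $\pi_0\Homeo(M,\partial M)$. By Theorem \ref{infinite}, it has infinite order in $\pi_0\Diff(M,\partial M)$.
\end{example}

\end{document}
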